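# Bogoliubov theory for rotating Bose gases without uniqueness or non-degeneracy of the condensate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine every low-lying eigenvalue of a trapped, rotating Bose gas in the Gross–Pitaevskii regime up to an error $o(1)$ as the particle number $N\to\infty$. The best previous error was $o(N)$. Nothing is assumed about the Gross–Pitaevskii minimizers: they may carry vortices, be degenerate, or form a continuum. We also prove that ground states condense only into those minimizers with the lowest Bogoliubov energy. The same theorem holds in the mean-field regime, where it answers a question of Nam and Seiringer.

## 1. Problem and result

### 1.1 The two models

Let $T\ge1$ have compact resolvent on $\mathfrak h$. On $\mathfrak h^N=\bigotimes_{\rm sym}^N\mathfrak h$ consider
$$H_N=\sum_{i}T_i+\sum_{i<j}V_N(x_i-x_j).$$
We write $B[\Psi]$ for a quadratic form, $\lambda_j(B)$ for its $j$-th min–max value, and $E_N=\lambda_1(H_N)$.

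**(GP)** Here $\mathfrak h=L^2(\mathbb R^3)$ and $T=(-i\nabla+A)^2+U$. The real functions $A,U$ are smooth with all derivatives polynomially bounded, and $U\ge\max(1,c|x|^s)$ for some $c,s>0$. Rotation corresponds to linear $A$. The interaction is $V_N=N^2V(N\cdot)$, where $0\le V\in L^2$ is radial and compactly supported, with scattering length $\mathfrak a$. With $g=8\pi\mathfrak a$, put
$$\mathcal E(u)=\langle u,Tu\rangle+\frac g2\int|u|^4 .$$

**(MF)** Here $\mathfrak h=L^2(\Omega)$ and $V_N=w/(N-1)$, where $w$ is real and even and $w(x-y)^2\le C(T_x+T_y)$. Put $\mathcal E(u)=\langle u,Tu\rangle+\frac12\langle u\otimes u,w\,u\otimes u\rangle$. This is the trapped setting of [NS].

Let $e$ be the minimum of $\mathcal E$ on the unit sphere and $M$ the set of minimizers. Let $\gamma^{(n)}_\Psi$ be the $n$-particle density matrix of $\Psi$, with trace one. We use the following known result.

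**Theorem 0** ([LS], [NRS, Theorem 1.1] for GP; [LNR] for MF). *We have $E_N=Ne+o(N)$. If $\Psi_N$ are normalized and $H_N[\Psi_N]=Ne+o(N)$, then along a subsequence $\gamma^{(n)}_{\Psi_N}\to\int|u^{\otimes n}\rangle\langle u^{\otimes n}|\,d\nu(u)$ in trace norm for all $n$, for some probability measure $\nu$ on $M$.*

We call $\nu$ the de Finetti measure of the subsequence.

### 1.2 Previous results on the next order

In (GP) **without rotation**, the minimizer is unique, positive and non-degenerate. Bogoliubov theory was proved on the torus by Boccato, Brennecke, Cenatiempo and Schlein [BBCS]. It was proved in traps by Nam and Triay [NT] and by Brennecke, Schlein and Schraven [BSS]. **With rotation**, I know of no improvement on Theorem 0.

In (MF), Bogoliubov theory is known for a unique non-degenerate minimizer [S2, GS, LNSS] and for finitely many non-degenerate minimizers [NS]. Brooks and Seiringer [BS] obtained the ground state energy of translation-invariant gases whose minimizers form one transversally non-degenerate orbit.

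Degeneracy is unavoidable when vortices break an axial symmetry, which does happen [S1]. About degenerate minimizers, Nam and Seiringer write [NS, §2]: "we cannot give a full analysis for the excitation spectrum of $H_N$ (in particular, we cannot show that $H_N-Ne_{\rm H}$ is bounded from below uniformly in $N$)."

### 1.3 The Bogoliubov forms

Let $u\in M$ have Lagrange multiplier $\mu$. Put $q=1-|u\rangle\langle u|$ and $Q=q\otimes q$. The Hessian $\mathfrak q_u\ge0$ is the real quadratic form on $u^\perp\cap D(T^{1/2})$ given by
$$\mathcal E\big(\sqrt{1-\|z\|^2}\,u+z\big)=e+\mathfrak q_u(z)+O(\|T^{1/2}z\|^3).\tag{1}$$
Call $u$ *degenerate* if $\mathfrak q_u(z)=0$ for some $z\ne0$. Otherwise compactness gives $\mathfrak q_u(z)\ge c\|T^{1/2}z\|^2$, and $u$ is isolated in $M$ up to a phase.

On the Fock space over $u^\perp$, let $a_x$ be the annihilation field and $\mathcal N$ the number operator. Write $a^*a^*(\zeta)=\iint\zeta(x,y)a_x^*a_y^*$ and $\operatorname{Re}X=(X+X^*)/2$.

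In (MF), let $K_1$ have kernel $u(x)w(x-y)\overline{u(y)}$. On the form domain of $d\Gamma(qTq)$ put
$$\mathbb B_u=d\Gamma\big(q(T+w*|u|^2+K_1-\mu)q\big)+\operatorname{Re}a^*a^*(Qw\,u\otimes u).$$

In (GP) a renormalization is needed. Let $k(x)=\mathfrak a\chi_0(x)/|x|$, where $0\le\chi_0\le1$ is a smooth radial cutoff equal to $1$ near $0$. Take its support so small that $\|k(x-y)\,u\otimes u\|\le\frac12$ for all $u\in M$. Put
$$\tau=T+g|u|^2,\qquad \eta=Q(k\,u\otimes u),\qquad \zeta=g\,\delta(x-y)\,u\otimes u-(\tau_x+\tau_y)\eta .$$
We identify kernels with integral operators. Section 6.1 shows that $\zeta\in L^2$ and that $\tau^{1/2}\eta$ is bounded. Define $G$ by $\langle z,Gz\rangle=\|\tau^{1/2}\eta\bar z\|^2$, let $c_x=a_x+a^*(\eta(x,\cdot))$, and set
$$\mathbb B_u[\Phi]=\|\tau^{1/2}c\,\Phi\|^2+\mathbb M_u[\Phi],$$
$$\mathbb M_u=d\Gamma\big(q(g|u|^2-\mu-G)q\big)+\operatorname{Re}a^*a^*(Q\zeta)+\tfrac12\langle k\,u\otimes u,\zeta\rangle-\tfrac g2\int|u|^4 .$$
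Here $c\Phi$ is the Fock-space-valued function $x\mapsto c_x\Phi$, and $\tau$ acts on $x$. The domain consists of the $\Phi$ with $\mathcal N[\Phi]+\|\tau^{1/2}c\Phi\|^2<\infty$. The form depends on $V$ only through $\mathfrak a$.

The *symbol* of such a form is obtained by replacing $a_x$ by $z(x)$ and dropping constants. In both models the symbol of $\mathbb B_u$ is $\mathfrak q_u$. In (GP) this follows from $\langle z\otimes z,(\tau_x+\tau_y)\eta\rangle=2\langle z,\tau\eta\bar z\rangle$. We set $\mathbb B_u=+\infty$ off its domain.

### 1.4 The theorem

Put $b(u)=\lambda_1(\mathbb B_u)$. With $[u]$ running over $M$ modulo phases, put
$$\beta_j=\inf\big\{L:\ \#\{([u],l):\lambda_l(\mathbb B_u)\le L\}\ge j\big\}.$$
These are the min–max values of $\bigoplus_{[u]}\mathbb B_u$.

**Theorem 1.** *In both (GP) and (MF), with no assumption on $M$, the following hold.*

*(a) The function $b$ is finite and lower semicontinuous on the compact set $M$, and*
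$$E_N=Ne+\min_{u\in M}b(u)+o(1).$$

*(b) For every fixed $j$, $\ \lambda_j(H_N)=Ne+\beta_j+o(1)$.*

*(c) If normalized states satisfy $H_N[\Psi_N]\le Ne+C$ and have de Finetti measure $\nu$, then*
$$\liminf\big(H_N[\Psi_N]-Ne\big)\ge\int b\,d\nu .$$
*In particular, for ground states $\nu$ is supported on the minimizers of $b$.*

If a minimizer of $b$ is degenerate, for example because it breaks an axial symmetry, then all $\beta_j$ coincide (Section 5). In that case $\lambda_j(H_N)-E_N\to0$ for every $j$. Unlike the non-rotating results [BBCS, NT, BSS], the theorem gives no rate for the $o(1)$.

### 1.5 Method

The method has a parallel in Henning and Yadav's finite element analysis of rotating condensates [HY]. They do not fix a ground state in advance. They compare each approximate minimizer with a ground state chosen to fit it, and work on a *slice* that excludes the flat direction. On the slice a Gårding inequality gives stability, and the error is decomposed as in (1).

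We work with $N$-body states, using slices of finite codimension that exclude all flat directions at once. The uncertainty principle prevents us from imposing a slice condition exactly. Lemma 4 shows that it can be imposed as a penalty of strength $\varepsilon$, at a cost $O(\sqrt\varepsilon)$ uniformly in $N$, provided the slice is chosen to fit the state.

Other ideas are borrowed as follows.

- Excitation vectors come from [LNSS].
- Localizing a ground state to make it condense appears in [BS].
- The squares in Section 6 adapt those of Brooks [B] and of [BFS, NNRT].
- In finite dimensions, (a) corresponds to Melin's inequality [M] and to Deleporte's quantum selection theorem [D].

## 2. Preliminaries and local estimates

Let $\mathcal X$ be the Schwartz space in (GP) and $D(T^{1/2})$ in (MF). Let $P_\Lambda=\mathbf 1(T\le\Lambda)$. Sequences may be indexed by any infinite set of $N$.

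**Compactness.** The range of $P_\Lambda$ lies in $\mathcal X$. Let $0\le D_N\le CP_\Lambda$, and let $u_N$ minimize $\mathcal E(u)+\langle u,D_Nu\rangle$ on the sphere, with minima tending to $e$. Then $D_Nu_N\to0$, and a subsequence of $u_N$ converges in $\mathcal X$ to a point of $M$. In particular $M$ is compact in $\mathcal X$.

Indeed, the compact resolvent and the convergence of the energies give convergence in $D(T^{1/2})$. In (GP), Agmon's estimate for the Euler–Lagrange equation bounds every polynomial moment of $u_N$. Interior elliptic estimates on unit balls then bound every Schwartz seminorm, and bounded subsets of Schwartz space are precompact.

**Finite-rank changes of the particles.** Choose $C_1$ so large that $\hat H_N=H_N+C_1N$ satisfies
$$\hat H_N[\Psi]=\tfrac N2h[\Psi],\qquad h=T_1+T_2+(N-1)V_N(x_1-x_2)+2C_1\ge\tfrac12(T_1+T_2).$$
Let $P$ be a finite-rank projection with range in $\mathcal X$. For $Z,Z'\in\mathbb C1+P\mathcal B(\mathfrak h)P$, uniformly in $N$,
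$$h[(Z\otimes Z')\psi]\le C_P\|Z\|^2\|Z'\|^2\,h[\psi].\tag{2}$$
In (MF) this holds because $h$ is comparable to $T_1+T_2$. In (GP) use also
$$P_1V_NP_1\le C_P\|V_N\|_{L^1}\le C_P/N.\tag{3}$$

**Localization.** Let $X=d\Gamma(F)$ for a projection $F$, and put $\Psi_n=\mathbf 1(X=n)\Psi$. Let $B$ be a sum of one- and two-body terms. Suppose $\pm B\le C\mathcal A$, where $\mathcal A[e^{i\theta X}\Psi]\le C\mathcal A[\Psi]$ for all $\theta$. Then
$$\sum_{m,n}|B(\Psi_m,\Psi_n)|\le C\mathcal A[\Psi].\tag{4}$$
This holds because only $|m-n|\le2$ contributes, and $\sum_n\mathcal A[\Psi_n]$ is the average of $\mathcal A[e^{i\theta X}\Psi]$ over $\theta$.

Take $u\in M$, $X=\mathcal N_u:=d\Gamma(q)$, and smooth real functions with $\chi^2+\tilde\chi^2=1$. Then (2) and (4) give the IMS formula
$$H_N[\chi(\mathcal N_u/N)\Psi]+H_N[\tilde\chi(\mathcal N_u/N)\Psi]=H_N[\Psi]+O(N^{-2})\hat H_N[\Psi].\tag{5}$$

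**Admissible sequences.** An *admissible sequence* consists of unit vectors $u_N\to u\in M$ in $\mathcal X$ and operators $\varrho_N=|s_N\rangle\langle u_N|+|u_N\rangle\langle s_N|$, with $s_N\to0$ in $\mathcal X$. We require $u_N$ to be a critical point of $\mathcal E+\langle\cdot,\varrho_N\cdot\rangle$ on the sphere. Put $q_N=1-|u_N\rangle\langle u_N|$ and
$$K_N=H_N+d\Gamma(\varrho_N)-N\big(\mathcal E(u_N)+\langle u_N,\varrho_Nu_N\rangle\big).$$

We identify $\Psi=\sum_nu_N^{\otimes(N-n)}\otimes_s\phi_n$ with its excitation vector $(\phi_n)_{n\le N}$. This lies in the Fock space over $u_N^\perp$, viewed inside the Fock space over $\mathfrak h$. Then $d\Gamma(q_N)$ becomes $\mathcal N$.

A *test projection* is a finite-rank projection $F$ with range in $\mathcal X\cap u^\perp$. We write $F_N$ for the projection onto $q_N\operatorname{ran}F$.

**Proposition 2.** *There are constants $C_0\ge1$ and $\Lambda(\delta)$, $\delta>0$, depending only on the model, such that every admissible sequence satisfies the following for large $N$.*

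*(i) $\mathcal A_N:=K_N+C_0(\mathcal N+1)\ge\mathcal N+1$, and $d\Gamma(q_NP_\Lambda^\perp q_N)\le\delta\mathcal A_N$ for $\Lambda\ge\Lambda(\delta)$.*

*(ii) $\mathcal A_N[e^{i\theta d\Gamma(F_N)}\Psi]\le C_F\mathcal A_N[\Psi]$ for each test projection $F$ and all $\theta$.*

*(iii) If excitation vectors satisfy $(\mathcal N+1)^{1/2}(\Phi_N-\Phi)\to0$, then $\liminf K_N[\Phi_N]\ge\mathbb B_u[\Phi]$.*

*Moreover, for fixed $u\in M$ and large $N$:*

*(iv) If $L>\lambda_l(\mathbb B_u)$, there are $l$-dimensional subspaces of $\mathfrak h^N$ on which $H_N-Ne\le L$ and $\mathcal N_u\le C$ as forms.*

*(v) If $u$ is non-degenerate, there are $\vartheta,c,C>0$ such that $H_N-Ne\ge c\,\mathcal N_u-C$ on the subspace $\{\mathcal N_u\le\vartheta N\}$.*

We prove this in Sections 6 and 7. Its first consequence is the following.

**Lemma 3.** *For an admissible sequence, let $\tilde K_N$ be the form $K_N+d\Gamma(D_N)$ restricted to $\{\mathcal N\le\vartheta N\}$, where $0\le D_N\le q_N$ and $0<\vartheta\le1$. If $\tilde K_N\ge c\,\mathcal N-C$ with $c>0$, then $\liminf\lambda_l(\tilde K_N)\ge\lambda_l(\mathbb B_u)$ for every $l$.*

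*Proof.* Let $\Psi$ be a normalized eigenvector with eigenvalue $\lambda\le C$. Then $\mathcal A_N[\Psi]\le C$. Let $F$ project onto $q\operatorname{ran}P_{\Lambda(\delta)}$, and put $X=d\Gamma(F_N)$. This operator commutes with $\mathcal N$, and $X\le\mathcal N$. The eigenvalue equation, (ii) and (4) give
$$(\tilde K_N-\lambda)[X\Psi]=-\tfrac12\sum_{m,n}(m-n)^2\tilde K_N(\Psi_m,\Psi_n)\le C_F .$$
Thus $c\langle X^3\rangle\le C\langle X^2\rangle+C_F$, and so $\langle X^3\rangle\le C_F$. Since $q-F\le qP_{\Lambda(\delta)}^\perp q$, (i) gives $\langle\mathcal N-X\rangle\le C\delta+o(1)$.

As $\delta$ is arbitrary, these two bounds show that $\mathcal N$ is uniformly integrable in the states $\Psi$. They also show that, for $\delta$ small and $n$ large, $\Psi$ is close to the finite-dimensional space $\{\mathcal N=X\le n\}$, which converges as $N\to\infty$. Hence the excitation vectors are precompact in the norm $\|(\mathcal N+1)^{1/2}\cdot\|$.

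If $\lambda_l(\tilde K_N)$ stays bounded, the first $l$ eigenvectors therefore have orthonormal limits along a subsequence. Apply (iii) to their linear combinations. ∎

## 3. Choosing the slice

Fix $P=P_\Lambda$ with $\Lambda\ge\Lambda(1/(4C_0))$ so large that:

- $\|P^\perp u\|^2\le\frac14$ for all $u\in M$;
- every normalized state with $\langle d\Gamma(P)\rangle<N/2$ has energy at least $E_N+N$.

The second requirement can be met because $\hat H_N\ge\frac12d\Gamma(T)$ and $E_N\le CN$.

For a unit vector $v\in\operatorname{ran}P$ put $P_v=P-|v\rangle\langle v|$. The slice through $v$ is $\ker P_v$.

**Lemma 4.** *Let $\Psi$ be normalized with $H_N[\Psi]\le E_N+C_2$, and let $0<\varepsilon\le1$. There are random normalized states $\Psi_s$ and unit vectors $v_s\in\operatorname{ran}P$ such that*
$$\mathbb E\,\big(H_N+\varepsilon\,d\Gamma(P_{v_s})\big)[\Psi_s]\le H_N[\Psi]+C\sqrt\varepsilon,\qquad\big\|\mathbb E\gamma^{(n)}_{\Psi_s}-\gamma^{(n)}_\Psi\big\|_1\le\frac{Cn}{\sqrt N}.$$
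*The constant $C$ depends only on the model, $P$ and $C_2$.*

*Proof.* Let $d=\operatorname{rank}P$ and $r=d^2$. Let $O_1,\dots,O_r$ be a Hilbert–Schmidt orthonormal basis of the Hermitian operators on $\operatorname{ran}P$, and put $X_l=d\Gamma(O_l)$. Let $\varphi>0$ be such that $\varphi^2$ is the centred Gaussian density of variance $\sigma^2=N/\sqrt\varepsilon$. For $s\in\mathbb R^r$ put
$$\tilde\Psi_s=\varphi(X_r-s_r)\cdots\varphi(X_1-s_1)\Psi .$$
Choose $s$ with probability density $\|\tilde\Psi_s\|^2$, and let $\Psi_s=\tilde\Psi_s/\|\tilde\Psi_s\|$.

*Energy.* We have $\int\varphi(x-t)\varphi(y-t)\,dt=\mathbb E\,e^{i\theta(x-y)}$ for a centred Gaussian $\theta$ of variance $1/(4\sigma^2)$. Applying this $r$ times, with independent $\theta_l$, gives
$$\mathbb E|\Psi_s\rangle\langle\Psi_s|=\mathbb E\,|Z_\theta^{\otimes N}\Psi\rangle\langle Z_\theta^{\otimes N}\Psi|,\qquad Z_\theta=e^{i\theta_rO_r}\cdots e^{i\theta_1O_1}.\tag{6}$$
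This proves the bound on density matrices.

By (2), the second derivatives of $\theta\mapsto\frac N2h[(Z_\theta\otimes Z_\theta)\Psi]$ are bounded by $CN$, uniformly in $\theta$. The linear Taylor term has mean zero, so
$$\mathbb E H_N[\Psi_s]\le H_N[\Psi]+CN/\sigma^2=H_N[\Psi]+C\sqrt\varepsilon.\tag{7}$$

*Variances.* Directly after the $l$-th factor is applied, the mean of $(X_l-s_l)^2$ is $\sigma^2$. As in (6), integrating out the later factors conjugates $X_l$ by a random unitary. This changes $X_l$ by at most $CN|\theta|$ in norm. Hence
$$\mathbb E\sum_l\operatorname{Var}_{\Psi_s}X_l\le C(\sigma^2+N^2/\sigma^2)\le CN/\sqrt\varepsilon.\tag{8}$$

*The slice.* Let $\Gamma=NP\gamma^{(1)}_{\Psi_s}P$ and $t=\operatorname{Tr}\Gamma$. Let $v_s$ be a top eigenvector of $\Gamma$, so that $\langle d\Gamma(P_{v_s})\rangle=t-\|\Gamma\|$.

The operator $\sum_lO_l\otimes O_l$ is the flip on $\operatorname{ran}P\otimes\operatorname{ran}P$, and $\sum_lO_l^2=dP$. Bose symmetry therefore gives $\sum_lX_l^2=d\Gamma(P)(d\Gamma(P)+d-1)$. Also $\sum_l\langle X_l\rangle^2=\operatorname{Tr}\Gamma^2\le t\|\Gamma\|$. Thus
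$$\sum_l\operatorname{Var}X_l\ge t\,(t-\|\Gamma\|).$$
Treating $t\ge N/2$ and $t<N/2$ separately, we obtain
$$d\Gamma(P_{v_s})[\Psi_s]\le\frac2N\sum_l\operatorname{Var}_{\Psi_s}X_l+H_N[\Psi_s]-E_N .$$
Multiply by $\varepsilon$, take expectations, and use (7) and (8). ∎

## 4. Proof of Theorem 1(a) and (c)

### 4.1 Coercivity on a slice

Suppose unit vectors $v_N\in\operatorname{ran}P$ and normalized states $\Psi_N$ satisfy, for some fixed $\varepsilon>0$,
$$\big(H_N+\varepsilon\,d\Gamma(P_{v_N})\big)[\Psi_N]\le Ne+C.\tag{9}$$
For $\kappa>0$, let $e_N(\kappa)\ge e$ be the minimum of $\mathcal E(u)+\kappa\|P_{v_N}u\|^2$ on the sphere, attained at $u_N$.

Pass to a subsequence with $v_N\to v$. By Theorem 0 and (9), some point of $M$ lies in $\ker P_v$, so $e_N(\kappa)\to e$. By compactness we may assume $u_N\to u\in M$ in $\mathcal X$ and $P_{v_N}u_N\to0$. With $\varrho_N=\kappa(P_{v_N}-q_NP_{v_N}q_N)$ the sequence is admissible, and
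$$H_N+\kappa\,d\Gamma(P_{v_N})-Ne_N(\kappa)=K_N+\kappa\,d\Gamma(q_NP_{v_N}q_N).\tag{10}$$

For large $N$ we have $\|q_Nv_N\|^2=\|P_{v_N}u_N\|^2+\|P^\perp u_N\|^2\le\frac12$. Hence $q_N\le2q_N(P_{v_N}+P^\perp)q_N$. Proposition 2(i) with $\delta=1/(4C_0)$ now gives
$$K_N+\kappa_0\,d\Gamma(q_NP_{v_N}q_N)\ge\tfrac12\mathcal A_N-C_0\ge\tfrac12\mathcal N-C_0,\qquad\kappa_0:=2C_0.\tag{11}$$
For the choice $\kappa=\kappa_0$, (10) and (11) yield
$$H_N+\kappa_0\,d\Gamma(P_{v_N})\ge Ne_N(\kappa_0)-C_0.\tag{12}$$

**Corollary 5.** *We have $E_N=Ne+O(1)$, and $b$ is bounded below on $M$.*

*Proof.* Proposition 2(iv) gives $E_N\le Ne+C$. Apply Lemma 4 with $\varepsilon=1$ to a ground state. Some outcome $(\Psi_N,v_N)$ satisfies $(H_N+d\Gamma(P_{v_N}))[\Psi_N]\le E_N+C$. Thus (9) holds and $d\Gamma(P_{v_N})[\Psi_N]\le C$.

By (12), every subsequence has a further subsequence on which $E_N\ge Ne-C$. The bound on $b$ then follows from (iv). ∎

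**Proposition 6.** *Assume (9) with $0<\varepsilon\le1$. Along a subsequence there is $u\in M$ such that $\gamma^{(1)}_{\Psi_N}\to|u\rangle\langle u|$ and*
$$\liminf\Big(\big(H_N+\varepsilon\,d\Gamma(P_{v_N})\big)[\Psi_N]-Ne\Big)\ge b(u).$$

*Proof.* Constants may depend on $\varepsilon$. Corollary 5 gives $d\Gamma(P_{v_N})[\Psi_N]\le C$. Then (12) gives $e_N(\varepsilon)\le e_N(\kappa_0)\le e+C/N$.

Now use the admissible sequence for $\kappa=\varepsilon$, and call the form (10) $\tilde K_N$. The bound on $e_N(\varepsilon)$ and Corollary 5 imply
$$N\|P_{v_N}u_N\|^2\le C,\qquad\tilde K_N\ge\varepsilon\,d\Gamma(P_{v_N})-C.$$
Consequently
$$d\Gamma(q_NP_{v_N}q_N)\le2\,d\Gamma(P_{v_N})+2N\|P_{v_N}u_N\|^2\le C(\tilde K_N+C).$$
Together with (11), this gives $\tilde K_N\ge c\,\mathcal N-C$. So $\mathcal N[\Psi_N]\le C$, which proves condensation. The energy bound follows from Lemma 3 and $e_N(\varepsilon)\ge e$. ∎

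### 4.2 Removing the penalty

*Step 1: if $\gamma^{(1)}_{\Psi_N}\to|u\rangle\langle u|$ with $u\in M$, then $\liminf(H_N[\Psi_N]-Ne)\ge b(u)$.*

We may assume that $H_N[\Psi_N]-Ne$ converges to a finite limit. Apply Lemma 4, and put
$$I_s=(H_N+\varepsilon\,d\Gamma(P_{v_s}))[\Psi_s]-Ne\ge-C,\qquad d_s=1-\langle u,\gamma^{(1)}_{\Psi_s}u\rangle\ge0.$$
Then $\mathbb Ed_s\to0$. Choose $t_N\to\infty$ with $t_N\mathbb Ed_s\to0$, and an outcome for which $I_s+t_Nd_s$ is at most its mean. For these outcomes $d_s\to0$ and
$$I_s\le H_N[\Psi_N]-Ne+C\sqrt\varepsilon+o(1).$$
Apply Proposition 6 and let $\varepsilon\to0$.

Together with (iv), this characterizes $b(u)$ in terms of $H_N$. In particular $b$ does not depend on the cutoff $\chi_0$.

*Step 2: $b$ is lower semicontinuous.* Let $u_n\to u$ in $M$. By (iv) there are $N_n\to\infty$ and states with energy at most $N_ne+b(u_n)+1/n$ and with $\|\gamma^{(1)}-|u_n\rangle\langle u_n|\|_1\le1/n$. Step 1 gives $\liminf b(u_n)\ge b(u)$.

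*Step 3: proof of (c).* Let $O$ be a bounded self-adjoint $n$-body operator such that $\phi(u)=\langle u^{\otimes n},Ou^{\otimes n}\rangle$ satisfies $\phi\le b$ on $M$. For fixed $\varepsilon$, uniformly in $v$ and in normalized $\Psi$,
$$(H_N+\varepsilon\,d\Gamma(P_v))[\Psi]-Ne\ge\operatorname{Tr}O\gamma_\Psi^{(n)}-o(1).$$
Indeed, a sequence violating this would satisfy (9) and contradict Proposition 6.

Average this inequality using Lemma 4. Let $N\to\infty$ and then $\varepsilon\to0$. We obtain $\liminf(H_N[\Psi_N]-Ne)\ge\int\phi\,d\nu$.

By Stone–Weierstrass, functions of the form $\langle u^{\otimes n},Ou^{\otimes n}\rangle$ are dense among continuous phase-invariant functions on $M$. By Step 2, $b$ is an increasing limit of continuous phase-invariant functions. This proves (c).

Finally, (c) applied to ground states and (iv) give (a). ∎

## 5. Proof of Theorem 1(b)

Fix smooth functions with $\chi^2+\tilde\chi^2=1$, where $\chi=1$ on $[0,\vartheta/2]$ and $\operatorname{supp}\chi\subset(-\vartheta,\vartheta)$. The number $\vartheta>0$ is chosen small below.

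**Upper bound.** Let $L>\beta_j$. There are finitely many distinct $[u^i]$ and integers $l_i$ with $\sum l_i=j$ and $\lambda_{l_i}(\mathbb B_{u^i})<L$. Take the subspaces from (iv) and multiply them by $\chi(\mathcal N_{u^i}/N)$. By (5) and Corollary 5, the resulting spaces have dimension $l_i$, and $H_N-Ne\le L+o(1)$ on each.

It remains to bound the cross terms. In the variables $x_3,\dots,x_N$, let $\Pi_i$ project onto states with at most $\vartheta N$ particles orthogonal to $u^i$. It fixes the $i$-th space and commutes with $h$. Expanding in products of one-particle projections gives, for $i\ne i'$,
$$\|\Pi_i\Pi_{i'}\|\le\Big(\sum_{n\le\vartheta N}\binom Nn\Big)^2|\langle u^i,u^{i'}\rangle|^{N-2-2\vartheta N}.$$
For small $\vartheta$ this is exponentially small. So are the overlaps and the matrix elements of $H_N$ between different spaces. Hence $\lambda_j(H_N)\le Ne+L+o(1)$.

**Degenerate minimizers.** Suppose $\mathfrak q_u(z)=0$ with $z\ne0$. Since $\mathfrak q_u\ge0$, the vector $z$ is in the kernel of the associated real bilinear form. As $\mathfrak q_u$ is the symbol of $\mathbb B_u$, the Weyl translations $a_x\mapsto a_x+tz(x)$, $t\in\mathbb R$, leave $\mathbb B_u$ invariant.

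Far-apart translates of an approximate minimizer of the non-negative form $\mathbb B_u-b(u)$ are almost orthogonal. Therefore $\lambda_l(\mathbb B_u)=b(u)$ for every $l$. It follows that
$$\beta_j\le\Sigma:=\inf\{b(u):u\text{ degenerate}\},\qquad\inf\emptyset=\infty.$$

**Lower bound.** Let $L<\Sigma$. The set $\{b\le L\}$ is compact and consists of non-degenerate minimizers. Modulo phases it is therefore a finite set $u^1,\dots,u^m$, possibly empty. Choose $\vartheta$ so that (v) holds for each of them.

Put $\chi_i=\chi(\mathcal N_{u^i}/N)$, define $\tilde\chi_i$ likewise, and set
$$J_i=\chi_i\tilde\chi_{i-1}\cdots\tilde\chi_1\quad(1\le i\le m),\qquad J_0=\tilde\chi_m\cdots\tilde\chi_1 .$$
Then $\sum_{i=0}^mJ_i^*J_i=1$. For normalized $\Psi$ in the span of the first $j$ eigenvectors, (5) gives
$$(H_N-Ne)[\Psi]=\sum_{i=0}^m(H_N-Ne)[J_i\Psi]+O(1/N).\tag{13}$$
By Corollary 5, each summand is bounded.

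We claim that, uniformly in such $\Psi$,
$$(H_N-Ne)[J_0\Psi]\ge L\|J_0\Psi\|^2-o(1).\tag{14}$$
It suffices to check this along subsequences. If $\|J_0\Psi\|\to0$, use Corollary 5. If $\|J_0\Psi\|$ stays away from zero, let $\nu$ be a de Finetti measure of $J_0\Psi/\|J_0\Psi\|$.

The operators $\mathcal N_{u^i}/N$ commute up to $O(1/N)$ in norm, and hence so do the $\tilde\chi_i$. Thus $\|\mathbf 1(\mathcal N_{u^i}\le\vartheta N/2)J_0\|=O(1/N)$. Taking moments of $1-\mathcal N_{u^i}/N$ gives
$$\int|\langle u^i,u\rangle|^{2n}d\nu(u)\le(1-\vartheta/2)^n\quad\text{for all }n.$$
So $\nu$ gives no mass to $\{b\le L\}$, and (c) proves (14).

For $i\ge1$, the vector $J_i\Psi$ lies in $\{\mathcal N_{u^i}\le\vartheta N\}$. By (v), Lemma 3 applies to the restriction of $H_N-Ne$ to this subspace. The map $\Psi\mapsto(J_i\Psi)_i$ is an isometry, so (13), (14) and the min–max principle give
$$\liminf(\lambda_j(H_N)-Ne)\ge\min(L,\beta_j).$$
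Let $L\uparrow\Sigma$. ∎

## 6. Proof of Proposition 2 for (GP)

In finite-$N$ formulas we write $u,q,Q,\mu$ for the objects attached to $u_N$. We also write $\tau=T+\varrho_N+g|u_N|^2$ and $\boldsymbol\tau=\tau_x+\tau_y$. Then $\tau u=\mu u$, so $\boldsymbol\tau$ commutes with $Q$. For large $N$ we have $\tau\ge T/2$.

### 6.1 Two-body estimates

Let $f$ solve $-\Delta f+\frac12Vf=0$ with $f\to1$ at infinity. Put
$$f_N=f(N\cdot),\qquad\delta_N=NV_Nf_N,\qquad k_N=N(1-f_N)\chi_0 .$$
The function $\delta_N\ge0$ is radial, has integral $g$, and is supported in $|x|\le C/N$. Newton's theorem gives
$$0\le k_N\le k,\qquad|\nabla k_N|\le C|x|^{-2},\qquad k_N=k\ \text{ for }|x|\ge C/N.$$
Also $\|\nabla k_N\|_2^2\le CN$. For large $N$ we have $-2\Delta k_N=\delta_N-\xi$, with $\xi\in C_c^\infty$ independent of $N$. Below, these functions are evaluated at $x-y$.

Let $\Theta$ be a symmetric Schwartz function on $\mathbb R^6$. It may depend on $N$, provided it converges in Schwartz space. With $D=\nabla+iA$,
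$$\delta_N\Theta-(T_x+T_y)(k_N\Theta)=\xi\Theta+2\nabla k_N\cdot(D_x-D_y)\Theta-k_N(T_x+T_y)\Theta .$$
We record three facts.

**(T1)** The function $\delta_N\Theta-\boldsymbol\tau(k_N\Theta)$ converges in $L^2$. Indeed, $(D_x-D_y)\Theta$ vanishes on the diagonal. So the right side above has at worst a $|x-y|^{-1}$ singularity, and dominated convergence applies. The operator $\tau-T$ is bounded and converges in norm.

**(T2)** We have $\int\delta_N(x-y)\overline{u(y)}\,\Theta(x,y)\,dy=g\,\overline{u(x)}\,\Theta(x,x)+O(N^{-2})$ in $L^2$. This is Taylor's formula, since $\delta_N$ is even.

**(T3)** The kernel $Q(k_N\Theta)$ converges in $L^2$, and in operator norm from $\mathfrak h$ to $D(T^{1/2})$. The second statement follows from the Schur test, because $k_N\to k$ in $W^{1,1}$. Moreover $\|\tau_x^{1/2}Q(k_N\Theta)\|_{L^2}\le C\sqrt N$.

In particular $\zeta\in L^2$ and $\tau^{1/2}\eta$ is bounded, as asserted in Section 1.3.

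### 6.2 An exact identity

Fix a test projection $S$, possibly zero, and let $\varphi_1,\dots,\varphi_d$ be an orthonormal basis of $\operatorname{ran}S_N$ that converges in $\mathcal X$. Write $S^\perp=q-S_N$. Put
$$\Theta_0=u\otimes u,\qquad\Theta_i=u\otimes\varphi_i+\varphi_i\otimes u,\qquad\eta_i=Q(k_N\Theta_i),$$
$$a_0=a(u),\qquad\alpha_0=a_0^2/N,\qquad\alpha_i=a_0\,a(\varphi_i)/N\quad(i\ge1).$$
Let $\Pi$ project onto the span of the $\Theta_i$, so that $\Pi Q=0$. With $a_x$ the field on $u^\perp$, define
$$c^N_x=a_x+\sum_{i\ge0}a^*(\eta_i(x,\cdot))\,\alpha_i .$$
Consider the two squares
$$\mathcal C[\Psi]=\|\tau^{1/2}c^N\Psi\|^2=N\Big\|\tau_1^{1/2}\Big(q_1+\frac1N\sum_{j\ge2}(Qk_N\Pi)_{1j}\Big)\Psi\Big\|^2,$$
$$\mathcal R[\Psi]=\binom N2\big\|\big(V_N^{1/2}(1-f_N\Pi)\big)_{12}\Psi\big\|^2 .$$
On the symmetric two-body space put
$$Y=\delta_N\Pi-\boldsymbol\tau Qk_N\Pi,\qquad W=Y+Y^*-\Pi\delta_N\Pi+N^{-1}\Pi k_NY .$$
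We have $Y=(1-Q)\delta_N\Pi+Q(\delta_N-\boldsymbol\tau k_N)\Pi$. By (T1) and (T2), $Y$ and $W$ converge in norm.

Expand both squares. Apart from $V_N$, their two-body terms are $N^{-1}\sum_{i<j}$ of
$$\big[(\delta_N\Pi-Y)+\text{h.c.}+N^{-1}\Pi k_N(\delta_N\Pi-Y)\big]+\big[-\delta_N\Pi-\Pi\delta_N+\Pi f_N\delta_N\Pi\big].$$
This equals $-W$, because $f_N+k_N/N=1$ on the support of $\delta_N$. The one-body term of $\mathcal C$ is $d\Gamma(q\tau q)$. Its three-body term is
$$\sum_{i,j}\alpha_i^*d\Gamma(G_{ij})\alpha_j,\qquad\langle z,G_{ij}z\rangle=\langle\eta_i\bar z,\tau\eta_j\bar z\rangle .$$

Let $I=g\int|u|^4$. Use $d\Gamma(\tau)=d\Gamma(q\tau q)+\mu(N-\mathcal N)$ and $\mathcal E(u)+\langle u,\varrho_Nu\rangle=\mu-I/2$. We obtain
$$K_N=\mathcal C+\mathcal R+\mathcal M,\tag{15}$$
$$\mathcal M=\frac1N\sum_{i<j}W_{ij}-g\,d\Gamma(|u|^2)+\frac{NI}2-\mu\mathcal N-\sum_{i,j}\alpha_i^*d\Gamma(G_{ij})\alpha_j .$$

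### 6.3 Expansion of $\mathcal M$

Put $\zeta_N=Y\Theta_0$, so that $\zeta_N\to\zeta$ in $L^2$. Since $\Pi Y=\Pi\delta_N\Pi$, we have $W\Pi=Y+N^{-1}\Pi k_NY$. For unit vectors $z,z'\perp u$ write $z\vee u=(z\otimes u+u\otimes z)/\sqrt2$. By (T2), uniformly in $z,z'$,
$$\begin{aligned}
\langle\Theta_0,W\Theta_0\rangle&=I+N^{-1}\langle k_N\Theta_0,\zeta_N\rangle+O(N^{-2}),\\
\langle z\otimes u,W\Theta_0\rangle&=\langle z,g|u|^2u\rangle+O(N^{-1}),\\
QW\Theta_0&=Q\zeta_N,\\
\langle z\vee u,W\,z'\vee u\rangle&=2g\langle z,(|u|^2-S^\perp|u|^2S^\perp)z'\rangle+O(N^{-1}).
\end{aligned}$$

Write $\mathcal M$ in second quantization. On excitation vectors $a_0$ acts as $\sqrt{N-\mathcal N}$. We sort the terms by their number of excitation operators.

- **No excitation operators.** These terms are
$$\tfrac1{2N}\langle\Theta_0,W\Theta_0\rangle(N-\mathcal N)(N-\mathcal N-1)-I(N-\mathcal N)+\tfrac{NI}2 .$$
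They equal $\frac12\langle k_N\Theta_0,\zeta_N\rangle-\frac I2+O((\mathcal N+1)^2/N)$.
- **Linear terms.** Those from $W$ and from $-g\,d\Gamma(|u|^2)$ cancel up to $O((\mathcal N+1)^{3/2}/\sqrt N)$.
- **Quadratic terms.** They are read off from the last two matrix elements above, from $-g\,d\Gamma(q|u|^2q)-\mu\mathcal N$, and from $G_{00}\to G$.
- **The rest.** The cubic and quartic terms from $W$ are $O((\mathcal N+1)^{3/2}/\sqrt N)$, since $W$ is bounded. By (T3), so are the terms with $G_{ij}$, $(i,j)\ne(0,0)$.

Let $\mathbb M_u$ and $c$ be the objects attached to the limit $u$, extended by the same formulas to the Fock space over $\mathfrak h$. We have shown
$$\pm\Big(\mathcal M-\mathbb M_u+2g\,d\Gamma(S^\perp|u|^2S^\perp)\Big)\le o(1)(\mathcal N+1)+C_S\frac{(\mathcal N+1)^{3/2}}{\sqrt N}.\tag{16}$$
The same substitution for $a_0$ gives
$$\|(c^N-c)\Phi\|^2\le\Big(o(1)(\mathcal N+1)+C_S\frac{(\mathcal N+1)^2}N\Big)[\Phi].\tag{17}$$

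### 6.4 Proofs of (i), (ii), (iii) and (v)

**(i)** Take $S=0$. Since $M$ is compact in $\mathcal X$, (16) gives $\pm\mathcal M\le C(\mathcal N+1)$ for large $N$, with $C$ depending only on the model. For a suitable $C_0$, therefore,
$$\mathcal C+\mathcal R+\mathcal N+1\le\mathcal A_N\le C(\mathcal C+\mathcal R+\mathcal N+1).\tag{18}$$
From the definition of $c^N$ and $\tau\ge\frac\Lambda2P_\Lambda^\perp$,
$$d\Gamma(qP_\Lambda^\perp q)\le\frac4\Lambda\,\mathcal C+2\|(P_\Lambda^\perp\otimes1)\eta_0\|^2(\mathcal N+1).$$
The limiting kernels $\eta$ form a compact subset of $L^2$. So both coefficients are small for large $\Lambda$, uniformly over $M$.

**(ii)** Again take $S=0$. Put $Z=e^{i\theta F_N}$, so that $Zu=u$. Up to a unitary on the remaining particles, $c^N_xZ^{\otimes N}\Psi$ equals
$$Z_xc^N_x\Psi+a^*(\eta'(x,\cdot))\alpha_0\Psi,\qquad\eta'=(1\otimes Z^*-Z\otimes1)\eta_0 .$$
The operator $Z$ is uniformly bounded on $D(\tau^{1/2})$. Since $Z-1$ has finite rank, (T3) gives $\|\tau_x^{1/2}\eta'\|_{L^2}\le C_F$. Hence $\mathcal C[Z^{\otimes N}\Psi]\le C_F\mathcal A_N[\Psi]$.

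Next, $(1-f_N\Pi)(Z\otimes Z)=(1-f_N\Pi)+(Z\otimes Z-1)$. By (3), the last term contributes at most $C_F\,d\Gamma(F_N)[\Psi]$ to $\mathcal R$. Finally, $\mathcal N$ commutes with $Z^{\otimes N}$. Now use (18).

**(iii)** The assumed convergence and $\mathcal N\le N$ make the errors in (16) and (17) tend to zero. Thus $c^N\Phi_N\to c\Phi$. The $N$-dependent operator $\tau$ is at least $1-o(1)$ times its limit. Drop $\mathcal R$ in (15) and use lower semicontinuity of $\|\tau^{1/2}\cdot\|$. This gives
$$\liminf K_N[\Phi_N]\ge\mathbb B_u[\Phi]-2g\|u\|_\infty^2\,d\Gamma(q-S)[\Phi].$$
Let $S\uparrow q$.

**(v)** Take $u_N=u$ and $\varrho_N=0$. Let $\mathbb B'$ be obtained from $\mathbb B_u$ by replacing $\tau$ by $\min(\tau,\Lambda)$ in the square, and subtracting $2g\,d\Gamma(S^\perp|u|^2S^\perp)$.

For suitable $\Lambda$ and $S$, the symbol of $\mathbb B'$ is at least $c\|z\|^2$ with $c>0$. Otherwise take $\Lambda_n\to\infty$, $S_n\uparrow q$, and unit vectors $z_n$ with symbol at most $1/n$. Then $\|\min(\tau,\Lambda_n)^{1/2}(z_n+\eta\bar z_n)\|$ is bounded, so $z_n+\eta\bar z_n$ is precompact. Since $\|\eta\|<1$, so is $z_n$. A limit $z$ is a unit vector with $\mathfrak q_u(z)\le0$, contradicting non-degeneracy.

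We now use the following standard bound ([LNSS, Appendix A], [NNS]):

> If $\zeta'\in L^2$ and $d\Gamma(h')+\operatorname{Re}a^*a^*(\zeta')$ has symbol at least $c\|z\|^2$ with $c>0$, then this form is at least $c'\mathcal N-C$ for some $c'>0$.

After normal ordering, $\mathbb B'$ has this shape up to a finite constant. On $\{\mathcal N\le\vartheta N\}$, (15)–(17) give
$$K_N\ge\mathbb B'-(o(1)+C\sqrt\vartheta)(\mathcal N+1).$$
Choose $\vartheta$ small.

### 6.5 Proof of (iv)

Take $u_N=u$ and $\varrho_N=0$. Put $B=\frac12a^*a^*(\eta)$. Let $\Xi$ range over finite linear combinations of vectors $a^*(z_1)\cdots a^*(z_n)|0\rangle$ with $z_l\in\mathcal X\cap u^\perp$.

*The vectors $\Phi=e^{-B}\Xi$ are a core.* Put $\sigma=(1-\eta\eta^*)^{1/2}$. The operators $c(z)=a(z)+a^*(\eta\bar z)$ commute with each other, and $[c(z),c(z')^*]=\langle z,\sigma^2z'\rangle$. The kernel $\eta$ is Hilbert–Schmidt with norm at most $\frac12$. Hence $\tilde a(z)=c(\sigma^{-1}z)$ is a unitarily implemented Bogoliubov transform of $a$. Its vacuum is proportional to $e^{-B}|0\rangle$, and its number operator plus one is comparable to $\mathcal N+1$.

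In the new variables, $\|\tau^{1/2}c\Phi\|^2$ is the form of $d\Gamma(\sigma\tau\sigma)$. Also $a^*(z)$ equals $\tilde a^*(\sigma^{-1}z)$ plus a new annihilation operator. By induction on the degree, the vectors $e^{-B}\Xi$ are exactly the polynomials in the $\tilde a^*(\sigma^{-1}z_l)$ applied to the new vacuum. These are a form core for $d\Gamma(\sigma\tau\sigma)$.

*Trial states.* Regard $\Xi$ as an $N$-body state. For a test projection $S$ put
$$B_0=\tfrac12a^*a^*(\eta_0)\alpha_0,\qquad B_1=\tfrac12\sum_{i\ge1}a^*a^*(\eta_i)\alpha_i,\qquad\Psi^0=e^{-B_0}\Xi,\qquad\Psi=(1-B_1)\Psi^0 .$$
The $m$-th term of the exponential series has norm at most $C(m+1)^C2^{-m}$, and it converges as $N\to\infty$. For $i\ge1$ we have $\alpha_i^*\alpha_i\le\mathcal N/N$. Hence $\Psi^0$ and $\Psi$ converge to $\Phi$ in every norm $\|(\mathcal N+1)^n\cdot\|$. By (16), $\limsup\mathcal M[\Psi]\le\mathbb M_u[\Phi]$.

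*The square $\mathcal C$.* Write $c^N=c^0+c^1$, where $c^1$ collects the terms with $i\ge1$. The commutation relations give
$$c^0_xe^{-B_0}=e^{-B_0}a_x,\qquad[c^0_x,B_1]=c^1_x-d_x,\qquad d_x=\frac1{2N}\sum_{i\ge1}(\eta_0\bar\varphi_i)(x)\,a^*a^*(\eta_i)\,a_0\alpha_0 .$$
Therefore
$$c^N_x\Psi=e^{-B_0}a_x\Xi+r_x,\qquad r_x=-B_1e^{-B_0}a_x\Xi-c^1_xB_1\Psi^0+d_x\Psi^0 .$$
By (T3), $\|(\mathcal N+1)^{1/2}\tau^{1/2}r\|=O(N^{-1/2})$. In the middle term, the factor $\sqrt N$ from $\tau_x^{1/2}\eta_i$ is multiplied by two factors $N^{-1/2}$.

The function $x\mapsto a_x\Xi$ is a finite sum of Schwartz functions times fixed vectors. It follows that
$$\mathcal C[\Psi]\to\|\tau^{1/2}e^{-B}a\,\Xi\|^2=\|\tau^{1/2}c\Phi\|^2 .$$

*The square $\mathcal R$.* We have $\mathcal R[\Psi]=\frac12\iint V_N(x-y)\|\psi_{xy}\Psi\|^2$. With $a'$ the field on $\operatorname{ran}S^\perp$, on the support of $V_N$,
$$\psi_{xy}=a_yc^N_x-\sum_ia^*(\eta_i(x,\cdot))\alpha_ia_y+\sum_i\big((1-Q)k_N\Theta_i\big)(x,y)\,\alpha_i+a_0\big(u(x)a'_y+u(y)a'_x\big).$$
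We bound the pieces in turn.

- The Sobolev and diamagnetic inequalities give $V_N(x-y)\le C\tau_x$. So $a_yr_x$ contributes $O(1/N)$.
- The term $a_ye^{-B_0}a_x\Xi$ and the two sums each contribute $O(\|V_N\|_1)=O(1/N)$. Here we use that $\sup_x\|\eta_i(x,\cdot)\|\le C$, and that $(1-Q)k_N\Theta_i$ is bounded and rapidly decaying, uniformly in $N$.
- The last term contributes at most $2\|V\|_1\|u\|_\infty^2\,d\Gamma(S^\perp)[\Psi]$.

Altogether
$$\limsup\,(H_N-Ne)[\Psi]\le\mathbb B_u[\Phi]+C\,d\Gamma(S^\perp)[\Phi],$$
with $C$ independent of $S$. The map $\Phi\mapsto\Psi$ is linear, and the estimates are uniform on the unit sphere of any finite-dimensional subspace of the core. Choose an $l$-dimensional subspace on which $\mathbb B_u<L$, and then choose $S$ large. ∎

## 7. Proof of Proposition 2 for (MF)

Let $\mathcal T=d\Gamma(q_NTq_N)$. Let $\mathbb B_N$ be the (MF) Bogoliubov form built from $T+\varrho_N$ and its stationary state $u_N$. Theorem 1 of [NS] holds for any stationary state, degenerate or not. Applied to the one-body operator $T+\varrho_N+1$, it states that on $\{\mathcal N\le N\}$, with $\mathbb B_N$ compressed to this subspace,
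$$(K_N-\mathbb B_N)^2\le CN^{-1}(\mathcal T\mathcal N^2+1).$$
The constant depends only on the bound for $w^2$ and on the kinetic energy of $u_N$. Taking square roots, for every $\delta>0$,
$$\pm(K_N-\mathbb B_N)\le\delta\mathcal T+C_\delta\mathcal N^2/N+CN^{-1/2}.\tag{19}$$
The hypothesis on $w$ gives $(w*|u_N|^2)^2\le CT$ and $\|w\,u_N\otimes u_N\|\le C$. Hence
$$\pm(\mathbb B_N-\mathcal T)\le\delta\mathcal T+C_\delta(\mathcal N+1).\tag{20}$$

For large $C_0$, the form $\mathcal A_N$ is therefore comparable to $\mathcal T+1$. This gives (i). It also gives (ii), since $e^{i\theta F_N}$ is uniformly bounded on $D(T^{1/2})$.

For (iii) we may assume that $\mathcal T[\Phi_N]$ is bounded. By (19), $(K_N-\mathbb B_N)[\Phi_N]\to0$. The one-body coefficient of $\mathbb B_N-\mathcal T$ converges in the norm of forms on $D(T^{1/2})$, and its pair kernel converges in $L^2$. With (20) this gives
$$(\mathbb B_N-\mathcal T)[\Phi_N]\to(\mathbb B_u-d\Gamma(T))[\Phi].$$
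Lower semicontinuity of $d\Gamma(T)$ proves (iii).

For (iv), use (19) on vectors with finitely many excitations, which form a core.

For (v), the bound quoted in Section 6.4 gives $\mathbb B_u\ge c\,\mathcal N-C$. With (20) this improves to $\mathbb B_u\ge c'\mathcal T-C$. Apply (19), choosing first $\delta$ and then $\vartheta$ small. ∎

This completes the proof of Theorem 1.
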